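\documentclass[a4paper,11pt]{amsart}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\F}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\G}{\Gamma}
\newcommand{\La}{\Lambda}
\newcommand{\la}{\lambda}
\newcommand{\ep}{\varepsilon}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\covol}{covol}
\DeclareMathOperator{\diag}{diag}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}
\newtheorem{exe}[thm]{Example}
\numberwithin{equation}{section}

\title[The Baily--Borel theorem for products of Drinfeld spaces]{On the Baily--Borel theorem for arithmetic quotients of products of Drinfeld spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

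\begin{document}

\begin{abstract}
We decide for which arithmetic groups over a global function field, acting on a product of Drinfeld spaces, the theorem of Baily and Borel holds. It was known for $GL_r$ with one place at infinity. We prove it, together with the Koecher principle, for Hilbert modular groups of every rank and more generally for $SL_m(D)$, with $D$ a division algebra, whenever a certain character of the units has finite order. We show that it fails for all the remaining non-cocompact groups, in particular for every isotropic unitary group.
\end{abstract}

\maketitle

\section{Introduction}
Let $\G$ be an arithmetic group acting on a bounded symmetric domain $\mathcal D$. By the theorem of Baily and Borel \cite{BB}, the automorphic forms for $\G$ make up a finitely generated graded ring, whose $\Proj$ is a normal projective variety containing $\G\backslash\mathcal D$ as a dense open subset. If the boundary has codimension at least two, the growth condition in the definition of automorphic forms is superfluous. This is the {\em Koecher principle}, and Hilbert modular forms provide its first instance.

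Over non-archimedean fields the role of $\mathcal D$ is played by Drinfeld's spaces and their products. The projectivity of compact quotients goes back to Mumford \cite{M1}, Mustafin \cite{Mus} and Kurihara \cite{Ku}. Non-compact quotients of finite volume exist only in positive characteristic. There the Baily--Borel theorem has been established for the congruence subgroups of $GL_r(A)$, where $A$ is the ring of functions on a curve which are regular outside {\em one} place. For $r=2$ this is due to Drinfeld \cite{Dr}, Goss \cite{Go} and Gekeler \cite{G1}. In higher rank it is the work of Kapranov \cite{Ka}, Pink \cite{Pi}, Gekeler \cite{G2}, H\"aberli \cite{Ha} and Basson, Breuer and Pink \cite{BBP}; integral and toroidal versions are in \cite{HY} and \cite{FKS}. All these constructions rest on Drinfeld modules.

Many other arithmetic groups act on such spaces. Hilbert modular groups lead to the moduli spaces of Anderson \cite{An} and Stuhler \cite{St}, central simple algebras to those of Laumon, Rapoport and Stuhler \cite{LRS}, and there are unitary groups as well. To our knowledge the Baily--Borel theorem has been neither proved nor disproved for any non-compact quotient of these kinds. Even for $SL_2$ with two places at infinity, Alvarado and Bravo \cite[Section 2]{AB} recently observed that no theory of modular forms is available, and asked for one. Here we decide whether the theorem holds for all these groups at once.

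We fix some notation; full definitions are in Section \ref{SecSetting}. Let $K$ be a global function field, $S$ a set of $n\geqslant1$ places and $A$ the ring of $S$-integers. Let $C$ be a complete algebraically closed non-archimedean field with continuous embeddings $\iota_v:K_v\to C$ for $v\in S$. Let $G$ be a $K$-form of $SL_r$ together with isomorphisms $G_{K_v}\simeq SL_r$ for $v\in S$, and let $\G\subset G(K)$ be an $S$-arithmetic subgroup. It acts on the product $\HH$ of the $n$ Drinfeld spaces of dimension $r-1$. We assume that $G$ is isotropic over $K$, i.e., that $Y:=\G\backslash\HH$ is not compact. We leave aside the known case $G=SL_r$, $n=1$.

A tuple $w=(w_v)_{v\in S}$ of positive integers determines the character
\[ \chi:K^*\to C^*,\qquad \chi(a)=\prod_{v\in S}\iota_v(a)^{w_v}, \]
and the graded ring $M$ of modular forms whose weights are multiples of $w$. We say that $(\G,w)$ has the {\em Baily--Borel property} if $M$ is finitely generated and the natural map from $Y$ to the analytic space of $\Proj M$ is an open immersion. We say that $G$ is of {\em linear type} if $G=SL_m(D)$ for a central division $K$-algebra $D$ of degree $d$, and the given isomorphisms come from algebra isomorphisms $D\otimes K_v\simeq M_d(K_v)$.

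\begin{thm}\label{IntroMain}
The pair $(\G,w)$ has the Baily--Borel property if and only if $G$ is of linear type and $\chi(A^*)$ is finite.
\end{thm}

The condition holds for the Hilbert modular groups of totally real extensions, in every rank and with parallel weights. It also holds for every central simple algebra when $n=1$. It never holds for unitary groups, in contrast with the complex Picard modular surfaces.

We describe the contents of the sections.

\noindent Section \ref{SecSetting} contains the definitions and a construction of cusp forms by Poincar\'e series.

\noindent In Section \ref{SecEis} we attach to every lattice in $D^l$ a sequence of modular forms. They are the elementary symmetric functions of the terms of an Eisenstein series, and they replace the coefficients of Drinfeld modules. We prove by induction on $l$ that the map to projective space which they define has algebraic image, and that it is finite away from the images of the quotients of lower rank.

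\noindent In Section \ref{SecComp} we deduce the positive half of Theorem \ref{IntroMain}, in the following sharper form.

\begin{thm}\label{IntroPos}
Let $G=SL_m(D)$ be of linear type, with $m\geqslant2$ and $nd\geqslant2$, and let $\chi(A^*)$ be finite.
\begin{itemize}
\item[{\bf 1.}] {\em (Koecher principle)} Every weak modular form of positive weight is a modular form.
\item[{\bf 2.}] The ring $M$ is a finitely generated normal domain.
\item[{\bf 3.}] The space $Y$ is the analytic space of a Zariski open subset of $\Proj M$, whose complement has codimension $nd$.
\end{itemize}
\end{thm}

\noindent In Section \ref{SecFail} we prove the negative half. We find a sequence of points along which all modular forms of positive weight tend to zero, and we show that the Baily--Borel property forbids this.

\noindent Section \ref{SecEx} gives examples and lists some questions which remain open.

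Several of our tools have well known models. The combination of Eisenstein series, Poincar\'e series and the Remmert--Stein theorem is that of the complex theory \cite{BB}. Maps to projective space given by Eisenstein series are used for Drinfeld modular varieties in \cite{Ka}, \cite{G2} and \cite{Ha}. The obstruction in Section \ref{SecFail} is a version of the classical argument with units which shows that Hilbert modular forms of non-parallel weight are cuspidal.

\section{Setting and notation}\label{SecSetting}
Analytic spaces are Berkovich spaces over $C$, and we use the same letter for a variety and for its analytic space. Points have coordinates in complete extensions of $C$; those with coordinates in $C$ are called $C$-points. Vectors and matrices carry the maximum norm. We put $|a|_v:=|\iota_v(a)|$ and usually omit $\iota_v$. The notation $f\ll g$ means $f\leqslant cg$ for some constant $c$, and $f\asymp g$ means $f\ll g\ll f$.

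\subsection{Products of Drinfeld spaces}
For $r\geqslant1$, let $X^r$ be the open subset of the affine space of dimension $nr$ consisting of the $z=(z_v)_{v\in S}$ such that each $z_v$ is a column of $r$ entries which are linearly independent over $K_v$. Then $\HH^r:=X^r/\Gm^S$ is the product of the Drinfeld spaces. It is a connected open subset of $(\PP^{r-1})^n$, and $G_S:=\prod_v SL_r(K_v)$ acts properly on it. For $c\in\Gm^S$ we put $\chi(c):=\prod_v c_v^{w_v}$.

Each $z_v$ defines a norm $x\mapsto|xz_v|$ on row vectors $x\in K_v^r$. Put
\[ \rho(z_v):=\frac{|z_v|}{\min_{|x|_v=1}|xz_v|}\,,\qquad \vol(z_v):=\min_{g\in GL_r(K_v)}\ |\det g|_v^{-1}\prod_{i=1}^r|g_iz_v|\,, \]
where the $g_i$ are the rows of $g$. The norm has an orthogonal basis, and any such basis realizes the second minimum (see \cite{GI}). We shall use the three positive continuous functions
\[ H(z):=\prod_v|z_v|^{w_v},\qquad \nu(z):=\prod_v\vol(z_v)^{w_v/r},\qquad \rho(z):=\prod_v\rho(z_v)^{w_v}. \]
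Both $H$ and $\nu$ are multiplied by $|\chi(c)|$ under $z\mapsto cz$, and $\nu$ is $G_S$-invariant. The function $\rho\geqslant1$ descends to $\HH^r$, where the sets $\{\rho\leqslant R\}$ are compact. For each $g\in G_S$ one has $\rho(gz)\ll\rho(z)$. Completing a vector which realizes the first minimum to an integral matrix with unit determinant, one finds
\begin{equation}\label{EqNu} \nu\leqslant H\rho^{-1/r}. \end{equation}

A holomorphic function $f$ on $X^r$ has {\em weight} $k$ if $f(cz)=\chi(c)^{-k}f(z)$ for $c\in\Gm^S$. Its {\em norm} $\|f\|:=|f|\nu^k$ is then a function on $\HH^r$. Our basic example, of weight $r+1$, is
\[ \varphi_r(z):=\prod_v\bigl(z_{v,1}\cdots z_{v,r}\,(z_{v,1}+\dots+z_{v,r})\bigr)^{-w_v}. \]
One of the $r+1$ linear forms occurring at $v$ has absolute value $|z_v|$, and the other $r$ have determinant $\pm1$. Together with \eqref{EqNu}, this gives
\begin{equation}\label{EqPhi} \nu^rH\leqslant|\varphi_r|^{-1}\leqslant H^{r+1}\qquad\text{and}\qquad 0<\|\varphi_r\|\leqslant\rho^{-1/r}. \end{equation}

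\subsection{Arithmetic groups and modular forms}\label{SecGroups}
Let $G$ and $\G$ be as in the Introduction, and write $X=X^r$, $\HH=\HH^r$ and $N=n(r-1)$. The isomorphisms $G_{K_v}\simeq SL_r$ matter only up to conjugation by $GL_r(K_v)$. By the classification of the forms of $SL_r$ \cite[Section 26]{KMRT}, an isotropic $G$ which is not of linear type belongs to one of two further types. In both of them $m\geqslant2$ and $r=md\geqslant3$.
\begin{itemize}
\item {\em Mixed type}: $G=SL_m(D)$ and $S=S_1\sqcup S_2$ with $S_1,S_2\neq\emptyset$. The isomorphism at $v$ comes from $D\otimes K_v\simeq M_d(K_v)$, followed by $g\mapsto{}^tg^{-1}$ if $v\in S_2$.
\item {\em Unitary type}: $K'/K$ is a separable quadratic extension, $D$ is a central division $K'$-algebra of degree $d$ with an involution $x\mapsto\bar x$ of the second kind, and $G\subset SL_m(D)$ is the special unitary group of an isotropic hermitian form. Each $v\in S$ splits in $K'$ into places $v',v''$, at which $D$ splits. The isomorphism at $v$ comes from $D\otimes_{K'}K'_{v'}\simeq M_d(K_v)$.
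\end{itemize}

The group $\G$ is discrete in $G_S$. The quotient $Y=\G\backslash\HH$ is locally a quotient of $\HH$ by a finite group, hence a normal separated analytic space without boundary (cf.\ \cite[Section 6]{Dr} and \cite{B2}). We call $\G$ {\em neat} if it acts freely on $\HH(C)$. Sufficiently deep congruence subgroups are neat: their elements of finite order are unipotent, and the eigenvectors of a nontrivial unipotent matrix lie in a $K_v$-rational hyperplane.

\begin{defin}
A {\em weak modular form} of weight $k$ is a $\G$-invariant holomorphic function $f$ of weight $k$ on $X$. It is a {\em modular form} if it has moderate growth, i.e., if $\|f\|\ll\rho^c$ for some $c$. It is a {\em cusp form} if $\|f\|$ tends to zero at infinity on $Y$. We denote by $M_k$ the space of modular forms of weight $k$ and put $M:=C\oplus\bigoplus_{k\geqslant1}M_k$.
\end{defin}

\noindent For $r=2$ and $z_v={}^t(\zeta_v,1)$ the invariance reads $f(\gamma\zeta)=\prod_v(c_v\zeta_v+d_v)^{kw_v}f(\zeta)$. The ring $M$ is a domain, because $X$ is smooth and connected.

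\subsection{Results from analytic geometry}\label{SecAn}
Besides GAGA, we use the following standard facts (see \cite[Chapter 3]{B1} and \cite[Section 9.6]{BGR}). A morphism of separated spaces without boundary is proper if preimages of compact sets are compact. A proper morphism with finite fibres over $C$-points is finite, and it is a closed immersion if it is injective on $C$-points and on their tangent spaces. Holomorphic functions on a reduced connected proper space are constant. We also need two theorems of L\"utkebohmert \cite{Lu}.

\begin{thm}\label{ThmLut}
Let $B$ be a Zariski closed subset of a projective space $\PP$.
\begin{itemize}
\item[{\bf 1.}] {\em (Remmert--Stein)} If $Z$ is a closed analytic subset of $\PP-B$ of pure dimension $>\dim B$, then its closure in $\PP$ is an analytic subset.
\item[{\bf 2.}] {\em (Riemann extension)} If $B$ has codimension $\geqslant2$, then every holomorphic section of $\OO_{\PP}(j)$ over $\PP-B$ extends to $\PP$.
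\end{itemize}
\end{thm}

\subsection{Symmetric functions and Poincar\'e series}
In characteristic $p$ the largest terms of a series may cancel. We avoid this by using all the elementary symmetric functions of the terms.

\begin{lem}\label{LemSym}
Let $(\theta_i)_{i\in I}$ be a family of nowhere vanishing holomorphic functions of weight $k$. Assume that it is permuted by $\G$ and tends to zero uniformly on compact sets. Put $\mu:=\max_i|\theta_i|$ and $\prod_i(1+\theta_iT)=\sum_je_jT^j$. Then $e_j$ is a weak modular form of weight $jk$ and $|e_j|\leqslant\mu^j$. Equality holds at $z$ when $j$ is the number of indices with $|\theta_i(z)|=\mu(z)$.
\end{lem}

\begin{proof}
The series $e_j=\sum\theta_{i_1}\cdots\theta_{i_j}$ converges uniformly on compact sets, and its terms are bounded by $\mu^j$. For the stated $j$, exactly one term attains the bound at $z$.
\end{proof}

\begin{lem}\label{LemPoin}
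Let $z\in\HH(C)$ and $\varphi:=\varphi_r$.
\begin{itemize}
\item[{\bf 1.}] There is $c>0$ such that, for every $g\in G_S$, some cusp form $f$ of some weight $k\geqslant1$ satisfies $\|f\|\leqslant1$ everywhere and $\|f\|(gz)\geqslant c^k$.
\item[{\bf 2.}] Let $\G$ be neat and $z'\in\HH(C)-\G z$. For all large $j$, the $1$-jets of $f/\varphi^j$ at $z$ and $z'$ take all possible values as $f$ runs over the cusp forms of weight $j(r+1)$.
\end{itemize}
\end{lem}

\begin{proof}
{\bf 1.} Apply Lemma \ref{LemSym} to the functions $y\mapsto\varphi(g^{-1}\gamma y)$, $\gamma\in\G$. By \eqref{EqPhi}, the maximum of their norms is at most $1$ and tends to zero at infinity on $Y$. At $gz$ it is at least $\|\varphi\|(z)$. So $c=\|\varphi\|(z)^{1/(r+1)}$ works.

{\bf 2.} Let $\Sigma$ be the finite set of points of $\G z\cup\G z'$ at which $\|\varphi\|$ exceeds half of the smaller of $\|\varphi\|(z)$ and $\|\varphi\|(z')$. Choose a polynomial $P$ in the coordinates $z_{v,i}/z_{v,1}$ with prescribed $1$-jets at $z$ and $z'$, and with zero $1$-jet at the other points of $\Sigma$. Since $|P|\ll\rho^{\deg P}$, the norm of $P\varphi^{j_0}$ tends to zero at infinity on $\HH$ for some $j_0$. Thus $f_j:=\sum_\gamma(P\varphi^j)\circ\gamma$ is a cusp form for $j\geqslant j_0$.

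On small polydiscs around $z$ and $z'$ all the functions $\|\varphi\|\circ\gamma$ are constant. On these polydiscs, the terms of $f_j/\varphi^j$ which correspond to points outside $\Sigma$ are therefore $\ll2^{-j}$. So the $1$-jets of $f_j/\varphi^j$ at $z$ and $z'$ converge to the prescribed ones. It remains to apply this to a basis of the space of pairs of jets.
\end{proof}

\noindent By the first part, the map $\phi:Y\to\Proj M$ is defined everywhere when $M$ is finitely generated.

\section{Eisenstein series for groups of linear type}\label{SecEis}
In this section and the next, $G=SL_m(D)$ is of linear type and $E:=A^*\cap\ker\chi$ has finite index in $A^*$.

By Dirichlet's unit theorem, the product formula is, up to a factor, the only linear relation among the functions $\log|\cdot|_v$ on $E$. After replacing the absolute value of $C$ by a power, we may therefore assume that $|\cdot|_v^{w_v}$ is the normalized absolute value of $K_v$ for every $v\in S$. The same theorem allows us to {\em balance} any tuple $(b_v)$ of positive numbers: there is $\ep\in E$ such that $|\ep|_v^{w_v}b_v\asymp(\prod_ub_u)^{1/n}$ for all $v$.

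\subsection{Lattices and heights}
Fix an $A$-order $\OO$ of $D$. For $1\leqslant l\leqslant m$, a {\em lattice of rank $l$} is a finitely generated left $\OO$-submodule $\La$ of the space of rows $D^l$ which spans it. It is discrete and cocompact in $\prod_vM_{d\times ld}(K_v)$, on which we fix a Haar measure. There are finitely many lattices of rank $l$ up to right multiplication by $GL_l(D)$, by the Jordan--Zassenhaus theorem \cite[Theorem 26.4]{Re}.

Let $\G_\La$ be any neat subgroup of finite index in the stabilizer of $\La$ in $SL_l(D)$. Put $Y_\La:=\G_\La\backslash\HH^{ld}$, a space of dimension $N_l:=n(ld-1)$.

A nonzero $\la\in D^l$ gives matrices $\la_v\in M_{d\times ld}(K_v)$ of rank $d$. Hence $\la z\in X^d$ for $z\in X^{ld}$, and
\begin{equation}\label{EqComp}
H(z)\rho(z)^{-1}\prod_v|\la_v|_v^{w_v}\leqslant H(\la z)\leqslant H(z)\prod_v|\la_v|_v^{w_v}.
\end{equation}
Define the {\em first minimum} $h_\La(z):=\inf\{H(\la z):0\neq\la\in\La\}$. By the product formula, $\prod_v|\la_v|_v^{w_v}$ is bounded below on $\La-\{0\}$. So $h_\La$ is positive and, with a constant depending on $\La$,
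\begin{equation}\label{EqLow} \nu\ll\rho\,h_\La\,. \end{equation}

\begin{lem}\label{LemMink}
The following statements hold with constants independent of $\La$, $\la$ and $z$.
\begin{itemize}
\item[{\bf 1.}] $h_\La(z)\ll\covol(\La)^{1/ld^2}\,\nu(z)$.
\item[{\bf 2.}] $h_\La(z)^dH(\la z)\ll|\varphi_d(\la z)|^{-1}\leqslant H(\la z)^{d+1}$ for $0\neq\la\in\La$.
\item[{\bf 3.}] The number of $\la\in(\La-\{0\})/E$ with $H(\la z)\leqslant R\,h_\La(z)$ is bounded in terms of $R$.
\end{itemize}
\end{lem}

\begin{proof}
For $b>0$ consider the compact group
\[ L(b):=\Bigl\{x\in\prod_vM_{d\times ld}(K_v)\ :\ |x_vz_v|^{w_v}\leqslant b\ \text{ for all }v\Bigr\}. \]
Computing in orthogonal bases, one sees that its measure is $\asymp(b^n/\nu(z))^{ld^2}$. It contains a nonzero point of $\La$ as soon as this measure exceeds $\covol(\La)$. This proves {\bf 1}.

Apply {\bf 1} to the lattice $\OO$ of rank one and the point $\la z$. As $\OO\la\subset\La$, we get $h_\La(z)\leqslant h_\OO(\la z)\ll\nu(\la z)$. Now {\bf 2} follows from \eqref{EqPhi}.

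For {\bf 3}, scale $z$ so that $1\leqslant h_\La(z)\leqslant2$. After balancing, the vectors to be counted lie in $L(b)$ for some $b\geqslant1$ depending only on $R$. The subgroup $L(1/2)$ meets $\La$ trivially, and its index in $L(b)$ is bounded in terms of $b$.
\end{proof}

The next statement is a variant of Mahler's compactness criterion.

\begin{prop}\label{PropMahler}
Fix $\La$ and $R\geqslant1$. The points $z$ such that $\{\la\in\La:H(\la z)\leqslant R\,h_\La(z)\}$ spans $D^l$ over $D$ have relatively compact image in $Y_\La$.
\end{prop}

\begin{proof}
Scale $z$ so that $1\leqslant h_\La(z)\leqslant2$. Choose a basis $\la_1,\dots,\la_l$ among these vectors and balance each $\la_i$. Let $g\in GL_l(D)$ have rows $\la_i$, and put $y:=gz$ and $\La':=\La g^{-1}\supset\OO^l$. All the entries of $y$ are bounded in terms of $R$, hence so is $H(y)$. Lemma \ref{LemMink} and \eqref{EqNu} give
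\[ 1\leqslant h_\La(z)=h_{\La'}(y)\ll[\La':\OO^l]^{-1/ld^2}\rho(y)^{-1/ld}. \]
Thus both $\rho(y)$ and the index are bounded. There are only finitely many possibilities for $\La'$, so $g^{-1}$ lies in finitely many cosets $\widetilde\G g_i^{-1}$, where $\widetilde\G$ is the stabilizer of $\La$ in $GL_l(D)$. Hence $z=g^{-1}y$ lies in the $\widetilde\G$-orbit of a fixed compact subset of $\HH^{ld}$.

Finally, the reduced norm maps $\widetilde\G$ to the finitely generated group $A^*$. So $A^*\G_\La$ has finite index in $\widetilde\G$, and $A^*$ acts trivially on $\HH^{ld}$.
\end{proof}

\subsection{The Eisenstein map}
The function $z\mapsto\varphi_d(\la z)$ depends only on $E\la$. By \eqref{EqComp} and Lemma \ref{LemMink}, these functions tend to zero uniformly on compact sets. So we can put
\[ \prod_{\la\in(\La-\{0\})/E}\bigl(1+\varphi_d(\la z)T\bigr)=\sum_{j\geqslant0}e_{\La,j}(z)T^j,\qquad\mu_\La(z):=\max_\la|\varphi_d(\la z)|. \]
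The coefficient $e_{\La,j}$ is a weak modular form of weight $j(d+1)$ for $\G_\La$, and $e_{\La,1}$ is an Eisenstein series. Lemma \ref{LemMink} shows that
\begin{equation}\label{EqMu} \mu_\La\asymp h_\La^{-(d+1)}. \end{equation}

\begin{lem}\label{LemKappa}
There is an integer $\kappa$ such that, for every lattice $\La$ of rank $l\leqslant m$,
\begin{itemize}
\item[{\bf 1.}] $\max_{1\leqslant j\leqslant\kappa}|e_{\La,j}|^{1/j}=\mu_\La$ everywhere;
\item[{\bf 2.}] the algebra $C[e_{\La,1},\dots,e_{\La,\kappa}]$ has transcendence degree at least $N_l+1$.
\end{itemize}
\end{lem}

\begin{proof}
Both properties persist when $\kappa$ grows, so by Jordan--Zassenhaus we may fix $\La$. If $|\varphi_d(\la z)|=\mu_\La(z)$, then $H(\la z)\ll h_\La(z)$ by Lemma \ref{LemMink}. The number of such $E\la$ is therefore bounded independently of $z$, and {\bf 1} follows from Lemma \ref{LemSym}.

Take a $C$-point $z$ and a closed polydisc $\Delta\subset X^{ld}$ around it. The subset of $\Delta$ on which $e_{\La,j}=e_{\La,j}(z)$ for all $j$ is cut out by the equations with $j\leqslant\kappa$, if $\kappa$ is large. Let $\Delta'$ be an irreducible component of this subset through $z$. The zeros of the entire function $\sum_je_{\La,j}T^j$ are the same at all $C$-points of $\Delta'$. So each function $\varphi_d(\la\,\cdot\,)$ takes only countably many values on $\Delta'(C)$, and is therefore constant there.

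Let $z'\in\Delta'(C)$. The identity $\varphi_d(xz')^{-1}=\varphi_d(xz)^{-1}$ holds for $x\in\La$. By homogeneity and weak approximation it holds for all $x\in\prod_vM_{d\times ld}(K_v)$. Both sides are products of linear forms. Comparing the factors which involve only the first row of $x_v$, we find $z'=cz$ with $c\in(C^*)^S$, and then $\chi(c)^{d+1}=1$. Hence $\dim\Delta'\leqslant n-1$. So the transcendence degree is at least $\dim\Delta-(n-1)=N_l+1$.
\end{proof}

Fix such a $\kappa$ and put $\PP:=\PP^{\kappa-1}$. The forms $F_{\La,j}:=e_{\La,j}^{\kappa!/j}$, for $1\leqslant j\leqslant\kappa$, all have weight $k_1:=(d+1)\kappa!$. The vector $F_\La=(F_{\La,j})_j$ satisfies $|F_\La|=\mu_\La^{\kappa!}>0$, so it defines a morphism
\[ \pi_\La:Y_\La\longrightarrow\PP. \]
Let $Z_\La$ be the Zariski closure of its image. It is irreducible of dimension at least $N_l$, and it does not change if $\La$ is replaced by $\La g$. Let $B_l$ be the union of the finitely many $Z_\La$ with $\La$ of rank less than $l$; thus $B_1=\emptyset$.

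\subsection{Algebraicity of the image}

\begin{thm}\label{ThmImage}
Let $\La$ have rank $l\leqslant m$. Then $\pi_\La$ is finite over $\PP-B_l$, and $\dim Z_\La=N_l$.
\end{thm}

\begin{proof}
We first show that $\pi_\La$ is proper over $\PP-B_l$. For $l=1$ the space $Y_\La$ is compact by Proposition \ref{PropMahler}. Let $l\geqslant2$ and let $Q\subset\PP-B_l$ be compact. Choose finitely many homogeneous polynomials $P_i$, with coefficients of absolute value at most $1$, which cut out $B_l$. There is $\ep>0$ such that
\begin{equation}\label{EqFar} \max_i\frac{|P_i(F_\La(z))|}{|F_\La(z)|^{\deg P_i}}\geqslant\ep\qquad\text{whenever }\pi_\La(z)\in Q. \end{equation}

Take such a $z$, and let $W$ be the $D$-span of the $\la\in\La$ with $H(\la z)\leqslant R\,h_\La(z)$. Suppose that $W$ has dimension $l'<l$. Let $b$ be a matrix whose rows form a basis of $W$, and put $\La':=\{x\in D^{l'}:xb\in\La\}$. Then $e_{\La',j}(bz)$ is obtained from $e_{\La,j}(z)$ by discarding the $\la\notin W$. For these $\la$, Lemma \ref{LemMink} and \eqref{EqMu} give $|\varphi_d(\la z)|\ll R^{-1}\mu_\La(z)$. Therefore
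\[ |e_{\La,j}(z)-e_{\La',j}(bz)|\ll R^{-1}\mu_\La(z)^j\quad\text{and}\quad|F_\La(z)-F_{\La'}(bz)|\ll R^{-1}|F_\La(z)|. \]
The $P_i$ vanish at $F_{\La'}(bz)$, so the left side of \eqref{EqFar} is $\ll R^{-1}$, with a constant independent of $z$ and $W$. This is impossible if $R$ is large in terms of $\ep$. For such an $R$ we always have $W=D^l$, and Proposition \ref{PropMahler} shows that $\pi_\La^{-1}(Q)$ is compact.

Next, consider the fibre over a $C$-point of $\PP-B_l$. It is proper, and some $F_{\La,j}$ vanishes nowhere on it. For every form $f$ of weight $ik_1$, the function $f/F_{\La,j}^i$ is locally constant on the reduced fibre. These functions separate $C$-points by Lemma \ref{LemPoin}, whose proof applies to $\G_\La$ for any $l$. So the fibre is finite, and $\pi_\La$ is finite over $\PP-B_l$.

Finally, by induction on $l$ we have $\dim B_l<N_l$. The part of the image of $\pi_\La$ outside $B_l$ is a closed analytic subset of $\PP-B_l$ of pure dimension $N_l$. By Theorem \ref{ThmLut} and GAGA, its closure is algebraic of dimension $N_l$. Hence $\dim Z_\La\leqslant N_l$.
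\end{proof}

\section{The compactification}\label{SecComp}
We now prove Theorem \ref{IntroPos}, so we assume in addition that $m\geqslant2$ and $nd\geqslant2$.

It is enough to treat a normal subgroup $\G'$ of finite index in $\G$. Indeed, the ring for $\G$ is the ring of invariants of the finite group $\G/\G'$, and both $Y$ and $\Proj M$ are the corresponding quotients. So we may assume that $\G=\G_\La$ with $\La=\OO^m$. We drop $\La$ from the notation.

\subsection{Finite generation and the Koecher principle}
Since $\dim Z=N$, there are linear combinations $x_0,\dots,x_N$ of the $F_j$ which define a finite surjection $Z\to\PP^N$. They are algebraically independent. The compactness of $Z$ and \eqref{EqMu} give
\begin{equation}\label{EqX} \max_i|x_i|\asymp|F|\asymp h^{-k_1}. \end{equation}
Put $C[x]:=C[x_0,\dots,x_N]$.

\begin{prop}\label{PropFin}
Every weak modular form of positive weight is a modular form. The ring $M$ is normal, and it is a finite $C[x]$-module.
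\end{prop}

\begin{proof}
Let $V\subset\PP^N$ be the complement of the image of $Z\cap B_m$. This image has codimension at least $N_m-N_{m-1}=nd\geqslant2$. By Theorem \ref{ThmImage}, the map $(x_0:\dots:x_N):Y\to\PP^N$ is finite over $V$. The preimage of $V$ is not empty, because $\pi(Y)$ is Zariski dense in $Z$. Since $Y$ is reduced of pure dimension $N$, the direct image of its structure sheaf is torsion free on the connected smooth space $V$. Let $\delta\geqslant1$ be its rank.

Let $f$ be a weak modular form of weight $jk_1$, seen as a section of the pullback of $\OO_{\PP^N}(j)$. The coefficients of its characteristic polynomial $T^\delta+a_1T^{\delta-1}+\dots+a_\delta$ are meromorphic on $V$ and integral over the structure sheaf. So $a_i$ is a holomorphic section of $\OO_{\PP^N}(ij)$ over $V$. By Theorem \ref{ThmLut} and GAGA, it is a homogeneous polynomial of degree $ij$. The equation
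\[ f^\delta+a_1(x)f^{\delta-1}+\dots+a_\delta(x)=0 \]
holds over $V$, hence everywhere.

Applying this to $f^{k_1}$, we see that a weak modular form $f$ of any weight $k\geqslant1$ is integral over $C[x]$. By \eqref{EqX} it satisfies $|f|\ll h^{-k}$. Then $\|f\|\ll\rho^k$ by \eqref{EqLow}, so $f$ is a modular form.

Let $L$ be the field of quotients of modular forms of equal weight, and let $L_0$ be the subfield generated by the $x_i/x_0$. Every nonzero form divides a nonzero homogeneous element of $C[x]$. So each element of $L$ can be written with a denominator in $C[x]$, and hence has degree at most $\delta$ over $L_0$. The separable closure $L_1$ of $L_0$ in $L$ is then finite over $L_0$, and $L/L_1$ is purely inseparable of bounded exponent. As $L_1$ is finitely generated over a perfect field, $L/L_0$ is finite.

The fraction field of $M$ has degree at most $k_1$ over $L(x_0)$, so it is finite over that of $C[x]$. By Noether's theorem on the finiteness of integral closure, $M$ is a finite $C[x]$-module. It is normal because a quotient of forms which is integral over $M$ is holomorphic on the smooth space $X$.
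\end{proof}

\subsection{The open immersion}
Thus $\overline Y:=\Proj M$ is a normal projective variety of dimension $N$, and the $F_j$ define a finite morphism $\overline\pi:\overline Y\to Z$ with $\overline\pi\circ\phi=\pi$. Let $\partial\subset\overline Y$ be the common zero locus of the cusp forms of positive weight.

\begin{prop}\label{PropOpen}
The map $\phi$ is an isomorphism of $Y$ onto $\overline Y-\partial$.
\end{prop}

\begin{proof}
By Lemma \ref{LemPoin}, $\phi$ takes values in $\overline Y-\partial$ and is injective on $C$-points and on tangent spaces. For $f\in M_k$, the quotient
\begin{equation}\label{EqBr} [f]:=|f|\big/\max_i|x_i|^{k/k_1} \end{equation}
is a continuous function on $\overline Y$. On $Y$ we have $[f]\asymp|f|h^k\ll\|f\|$, by \eqref{EqX} and Lemma \ref{LemMink}.

Let $f_1,\dots,f_s$ be cusp forms which cut out $\partial$. The function $\max_i[f_i]$ is bounded below on every compact subset of $\overline Y-\partial$, and it tends to zero at infinity on $Y$. Hence $\phi:Y\to\overline Y-\partial$ is proper, and so it is a closed immersion. Its target is reduced and irreducible of dimension $N$, so it is an isomorphism.
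\end{proof}

\subsection{The boundary}
The following proposition completes the proof of Theorem \ref{IntroPos}.

\begin{prop}
We have $Z_{\OO^{m-1}}\subset\overline\pi(\partial)\subset B_m$. In particular $\dim\partial=N-nd$.
\end{prop}

\begin{proof}
Over $\PP-B_m$ the space $Y$ is proper, so it is closed in $\overline Y$. It is also dense. This gives the second inclusion.

For the first one, extend a $C$-point $z'$ of $X^{(m-1)d}$ to a $C$-point $z=(z',z'')$ of $X$. Take $t\in K$ with $|t|_v>1$ for all $v\in S$ and put $z^{(i)}:=(z',t^iz'')$. If $\la=(\la',\la'')\in\OO^{m-1}\times\OO$ and $\la''\neq0$, then \eqref{EqComp} at $z$ gives
\[ H(\la z^{(i)})=H\bigl((\la',t^i\la'')z\bigr)\gg|\chi(t)|^i, \]
uniformly in $\la$. So $h(z^{(i)})$ is eventually constant, and Lemma \ref{LemMink} shows that $F(z^{(i)})$ tends to $F_{\OO^{m-1}}(z')$. On the other hand $\nu(z^{(i)})\to\infty$, while $\nu/h$ is bounded on compact subsets of $Y$. Hence any accumulation point of the $z^{(i)}$ in $\overline Y$ lies in $\partial$, and its image is $\pi_{\OO^{m-1}}(z')$.

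The dimension follows from Theorem \ref{ThmImage}, since $\overline\pi$ is finite.
\end{proof}

\section{Failure of the Baily--Borel property in the remaining cases}\label{SecFail}
In this section $G$ is any isotropic group as in Section \ref{SecGroups}, and $w$ is arbitrary.

\subsection{A necessary condition}

\begin{prop}\label{PropNec}
Assume that $(\G,w)$ has the Baily--Borel property and let $z\in\HH(C)$. Then there are modular forms $x_0,\dots,x_N$ of positive weight such that $\max_i\|x_i\|$ is bounded below by a positive constant on the orbit $G_Sz$.
\end{prop}

\begin{proof}
Choose forms $x_0,\dots,x_N$ of a common weight $k_1$ such that $M$ is finite over $C[x_0,\dots,x_N]$. Define $[f]$ on $\overline Y=\Proj M$ by \eqref{EqBr}. Let $Q$ be a nonempty relatively compact open subset of $Y$; by hypothesis it is open in $\overline Y$. We first prove an inequality of Bernstein--Walsh type: there is $c_1$ such that
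\begin{equation}\label{EqBW} \sup\nolimits_{\overline Y}\,[f]\leqslant c_1^j\sup\nolimits_Q\,[f]\qquad\text{for all }j\geqslant1\text{ and }f\in M_{jk_1}. \end{equation}

Let $a_i$ be the coefficients of the minimal polynomial of $f$ over $C[x_0,\dots,x_N]$, and let $|a_i|$ be their Gauss norms. Then $[f]\leqslant\max_i|a_i|^{1/i}$, with equality at one of the finitely many points of $\overline Y$ above the Gauss point of $\PP^N$. So it suffices to bound $[f]$ at one such point $y$.

Extend scalars to a complete algebraically closed field over which $y$ lifts to a rational point. Join this point to a $C$-point of $Q$ by an irreducible curve (see \cite[Section 6]{M2}). Let $T$ be the normalization of the curve, and let $t_1,t_0\in T$ lie above these two points respectively. The curve $T-\{t_0\}$ is affine. On it, choose a nonconstant regular function $u$ and a section $\beta$ of the pullback of $\OO_{\PP^N}(-1)$ with $\beta(t_1)\neq0$. For large $R$ the affinoid $\{|u|\leqslant R\}$ contains $t_1$, and its Shilov boundary maps into $Q$. The maximum principle for the function $f\beta^j$ on this affinoid gives \eqref{EqBW}.

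The function $\psi:=\max_i\|x_i\|$ is continuous and positive on $Y$, and $[f]=\|f\|/\psi^j$. So there is $c_2$ such that every $f\in M_{jk_1}$ with $\|f\|\leqslant1$ on $Y$ satisfies $\|f\|\leqslant(c_2\psi)^j$. Apply this to the $k_1$-th power of the form in Lemma \ref{LemPoin}.1. We get $c_2\psi(gz)\geqslant c^{k_1}$ for all $g\in G_S$.
\end{proof}

\subsection{Modular forms near a cusp}
We have no Fourier expansions at our disposal. In their place we use a Schwarz lemma, proved by interpolation as in transcendence theory.

Let $\mathcal R$ be a finite product of valuation rings of fields $K_v$, $v\in S$, seen as a subset of a closed unit polydisc over $C$. Write $\Delta(a,\eta)$ for the closed polydisc of centre $a$ and radius $\eta$, and $|g|_Q$ for the supremum of $|g|$ on a set $Q$.

\begin{lem}\label{LemSchwarz}
Let $c\geqslant1$ and $0<\tau<1$. For $i\geqslant1$, let $g_i$ be holomorphic on $\Delta(0,1)$ with $|g_i|\leqslant c^i$. Suppose that, for large $i$, every point of $\mathcal R$ is within distance $\tau^i$ of a zero of $g_i$. Then there are $\eta,\ep>0$ such that $|g_i|_{\Delta(0,\eta)}\leqslant\exp(-\ep i^2)$ for large $i$.
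\end{lem}

\begin{proof}
After dividing $g_i$ by a constant of size about $c^i$, we may assume $|g_i|\leqslant1$.

Let $K_v$ have uniformizer $\varpi$ and residue field of order $q$, and let $q^{e-1}<J\leqslant q^e$. In Lagrange interpolation at a system of representatives modulo $\varpi^e$, the denominators have valuation at most $q^e/(q-1)<2J$. Rescaling, and treating one variable at a time, we find $c_1>1$ such that
\[ |P|_{\Delta(a,\eta)}\leqslant c_1^J|P|_{\mathcal R\cap\Delta(a,\eta)} \]
for all $a\in\mathcal R$, $0<\eta\leqslant1$ and all polynomials $P$ of degree less than $J$. Truncating the Taylor series of $g_i$ at $a$, we obtain
\begin{equation}\label{EqInt} |g_i|_{\Delta(a,\eta)}\leqslant c_1^J\max\bigl(\eta^J,\ |g_i|_{\mathcal R\cap\Delta(a,\eta)}\bigr). \end{equation}

First take $\eta=\tau^{i/2}$. The hypothesis on the zeros gives $|g_i|_{\mathcal R\cap\Delta(a,\eta)}\leqslant\tau^{i/2}|g_i|_{\Delta(a,\eta)}$. Let $J=\lfloor\ep_1i\rfloor$, where $\ep_1>0$ satisfies $c_1^{\ep_1}\tau^{1/2}<1$. Then \eqref{EqInt} forces $|g_i|_{\Delta(a,\eta)}\leqslant(c_1\tau^{i/2})^J$. As $a$ is arbitrary, there is $\ep_2>0$ with $|g_i|_{\mathcal R}\leqslant\exp(-\ep_2i^2)$ for large $i$.

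Now use \eqref{EqInt} again, with $a=0$, $\eta=1/(2c_1)$ and $J=\lfloor\ep_3i^2\rfloor$, where $0<\ep_3\log c_1<\ep_2$.
\end{proof}

Let $\alpha:\Gm\to G$ be a nontrivial cocharacter defined over $K$. At each $v\in S$ it decomposes the space of columns into weight spaces. Let $z_v^-$ be the component of $z_v$ of smallest weight, and put $z^-:=(z_v^-)_v$. Fix $t\in K$ with $|t|_v>1$ for all $v\in S$, and put $\sigma:=\alpha(t)$.

\begin{prop}\label{PropConst}
Let $f$ be a modular form, and let $z,z'\in X(C)$ satisfy $z^-=(z')^-$. Then $f(\sigma^iz')-f(\sigma^iz)\to0$ as $i\to\infty$.
\end{prop}

\begin{proof}
Put $f_i:=f\circ\sigma^i-f(\sigma^iz)$. By moderate growth, for each compact $Q\subset X$ there is $c$ with $|f_i|_Q\leqslant c^i$ for all $i\geqslant1$.

Let $U\subset G$ be the unipotent radical of the parabolic $K$-subgroup attached to $\alpha$, chosen so that $U(K_v)=1+\mathfrak u_v$, where $\mathfrak u_v$ consists of the matrices which strictly raise weights. Choose bases of the $\mathfrak u_v$ made of matrices so small that $u\mapsto(1+u)z$ maps the resulting unit polydisc into $X$. Let $\mathcal R$ be the set of points of $\prod_v\mathfrak u_v$ in this polydisc, and put $g_i(u):=f_i((1+u)z)$.

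The function $g_i$ vanishes at $u$ whenever $1+u\in\G_i:=\sigma^{-i}(\G\cap U(K))\sigma^i$. The group $\G\cap U(K)$ is cocompact in $U_S:=\prod_vU(K_v)$. So $U_S=\G_i\cdot\sigma^{-i}Q_U\sigma^i$ for a fixed compact set $Q_U$. The sets $\sigma^{-i}Q_U\sigma^i$ shrink to the identity at an exponential rate. Hence Lemma \ref{LemSchwarz} applies to the $g_i$.

Now consider the line
\[ z(s):=\frac{z'-sz}{1-s}=z+\frac{z'-z}{1-s}\,. \]
Since $z^-=(z')^-$ and every $z_v^-$ is nonzero, we have $z'-z=uz$ for some $u\in\prod_v(\mathfrak u_v\otimes C)$. The lemma therefore gives $R_0$ and $\ep>0$ such that $|f_i(z(s))|\leqslant\exp(-\ep i^2)$ for $|s|\geqslant R_0$ and large $i$. We carry this estimate to $z(0)=z'$ by a three circles argument.

The point $z(s)$ lies in $X$ for all $s$ outside the compact set
\[ \Sigma:=\{1\}\cup\{xz'_v/xz_v\ :\ v\in S,\ 0\neq x\in K_v^r\}\subset C^*. \]
Cover $\Sigma$ by finitely many discs $|s-a_j|\leqslant|a_j|/2$, ordered by increasing $|a_j|$. Choosing the exponents $l_1,l_2,\dots$ large one after the other, we obtain a polynomial $P=\prod_j(1-s/a_j)^{l_j}$ with $P(0)=1$ and $|P|<1/2$ on $\Sigma$. Take $R>1$ so large that $|P(s)|=R$ implies $|s|\geqslant R_0$.

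The affinoid $\{1/2\leqslant|P|\leqslant R\}$ contains $0$ and avoids $\Sigma$. On its Shilov boundary $|P|$ equals $1/2$ or $R$. For every integer $b\geqslant0$, the maximum principle for $f_i(z(s))P(s)^b$ gives
\[ |f_i(z')|\leqslant\max\bigl(c^i2^{-b},\ \exp(-\ep i^2)R^b\bigr). \]
With $b=\lfloor i^{3/2}\rfloor$ the right side tends to zero.
\end{proof}

\subsection{The obstruction}

\begin{lem}\label{LemGamma}
Assume that $G$ is not of linear type, or that $\chi(A^*)$ is infinite. Then there are a nontrivial $K$-cocharacter $\alpha$, an element $\gamma\in\G$ commuting with $\alpha$, a point $z\in X(C)$ and $c\in(C^*)^S$ such that $(\gamma z)^-=cz^-$ and $\chi(c)$ is not a root of unity.
\end{lem}

\begin{proof}
In the unitary case choose a basis whose first and last vectors form a hyperbolic pair, the others being an orthogonal basis of its orthogonal complement. In all cases let
\[ \alpha(t):=\diag(t^{-1},1,\dots,1,t)\in SL_m(D). \]
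Then $z_v^-$ consists of the first $d$ entries of $z_v$. The only exception is for $v\in S_2$ in the mixed case, where it consists of the last $d$ entries.

If $G$ is of linear type, the finitely generated group $A^*$ contains an element $\ep$ with $\chi(\ep)$ of infinite order. Take for $\gamma$ a positive power of $\alpha(\ep^{-1})$ which lies in $\G$, and take any $z$.

In the mixed case put $K':=K$, $T:=S$ and $T_1:=S_1$. In the unitary case let $T$ be the set of places of $K'$ above $S$, and $T_1:=\{v':v\in S\}$. In both cases $\emptyset\neq T_1\subsetneq T$. Define $\gamma(x)\in G(K)$ by
\[ \begin{array}{l|l|l}
 & d\geqslant2,\ x\in SL_1(D) & d=1\ (\text{so }m\geqslant3),\ x\in(K')^*\\ \hline
\text{mixed} & \diag(x,1,\dots,1) & \diag(x,x^{-1},1,\dots,1)\\
\text{unitary} & \diag(x,1,\dots,1,\bar x^{-1}) & \diag(x,\bar x/x,1,\dots,1,\bar x^{-1}).
\end{array} \]
It commutes with $\alpha$. It acts on $z^-$ through the components of $x$ at the places of $T_1$, and trivially at the places of $S_2$ in the mixed case.

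If $d=1$, Dirichlet's theorem provides a $T$-unit $x$ of absolute value $>1$ at all places of $T_1$. A positive power of $\gamma(x)$ lies in $\G$ and has $|\chi(c)|>1$, for any $z$.

Let $d\geqslant2$. The $x$ with $\gamma(x)\in\G$ form a $T$-arithmetic subgroup of $SL_1(D)$. The algebra $D$ splits at the places of $T-T_1$, so strong approximation \cite{Pr} shows that this subgroup is dense in $\prod_{u\in T_1}SL_d(K'_u)$. (This holds for non-congruence subgroups too, because the product has no proper subgroup of finite index.) So we can choose $x$ such that, at each $u\in T_1$, its characteristic polynomial is irreducible and separable and has no root of unity among its roots. Indeed, these conditions define a nonempty open set.

Choose an eigenvalue of $x$ in $C$ at each place of $T_1$. This defines $c$, with $c_v=1$ for $v\in S_2$ in the mixed case. If $\chi(c)$ were a root of unity for every choice, all ratios of eigenvalues at a given place would be roots of unity. As the determinant is $1$, so would be the eigenvalues themselves. Hence some choice works. The entries of the corresponding eigenvectors are linearly independent over $K_v$, by irreducibility. So these eigenvectors can be completed to a point $z\in X(C)$.
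\end{proof}

\begin{proof}[Proof of Theorem \ref{IntroMain}]
One direction is Theorem \ref{IntroPos}. For the other, take $\alpha,\gamma,z,c$ as in Lemma \ref{LemGamma} and put $z':=c^{-1}\gamma z$, so that $(z')^-=z^-$. Let $f\in M_k$ with $k\geqslant1$. Since $\gamma$ commutes with $\sigma$,
\[ f(\sigma^iz')=\chi(c)^kf(\gamma\sigma^iz)=\chi(c)^kf(\sigma^iz). \]
As $\chi(c)^k\neq1$, Proposition \ref{PropConst} shows that $f(\sigma^iz)\to0$. The function $\nu$ is $G_S$-invariant, so $\|f\|(\sigma^iz)\to0$ for every modular form $f$ of positive weight. By Proposition \ref{PropNec}, the Baily--Borel property fails.
\end{proof}

\section{Examples and open questions}\label{SecEx}

\begin{exe}[Hilbert modular groups]
Let $K/F$ be an extension of global function fields of degree $n\geqslant2$ in which a place $\infty$ of $F$ splits completely. Let $S$ be the set of places above $\infty$, and let $C$ be the completed algebraic closure of $F_\infty=K_v$. For $w=(1,\dots,1)$ the character $\chi$ is the norm from $K$ to $F$, which sends $A^*$ to the constants. So Theorem \ref{IntroPos} applies to $SL_r(A)$ for every $r\geqslant2$. In particular the holomorphic Hilbert modular forms of a given parallel weight form a finite dimensional space. For $r=2$, the quotient becomes a normal projective variety after adding finitely many points.
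\end{exe}

\begin{exe}[Central simple algebras]
If $n=1$, the group $A^*$ is finite. So the theorem applies to every $SL_m(D)$ with $m,d\geqslant2$ which splits at infinity. The boundary has codimension $d$ and the Koecher principle holds, although there is only one place at infinity. For $d=1$ the principle fails, because Drinfeld modular varieties are affine.
\end{exe}

\begin{exe}[Dependence on the embeddings]
Let $K=\F_q(t)$, $S=\{0,\infty\}$ and $\G=SL_r(\F_q[t,t^{-1}])$. Any $\theta_0,\theta_\infty\in C$ with $0<|\theta_0|<1<|\theta_\infty|$ occur as $\iota_0(t)$ and $\iota_\infty(t)$. The Baily--Borel property holds exactly when $\theta_0^{w_0}\theta_\infty^{w_\infty}$ is a root of unity. If $\theta_0$ and $\theta_\infty$ are multiplicatively independent, it fails for every $w$.
\end{exe}

\begin{exe}[Picard modular surfaces]
Let $K'=\F_q(t)$ with the involution $\bar t=t^{-1}$, let $K=\F_q(t+t^{-1})$, and let $S$ consist of the pole of $t+t^{-1}$. The group $SU_3(\F_q[t,t^{-1}])$ of the antidiagonal hermitian form is a lattice in $SL_3(\F_q((t)))$. It does not have the Baily--Borel property, whereas the lattice $SL_3(\F_q[t^{-1}])$ in the same group gives a Drinfeld modular surface.
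\end{exe}

The following points are not settled here.
\begin{enumerate}
\item When the Baily--Borel property fails, $Y$ may still have projective compactifications which do not come from the ring $M$. Our proof does not construct any.
\item In Theorem \ref{IntroPos} the boundary is related to the quotients of lower rank only through the finite map $\overline\pi$. We expect a stratification like the one obtained in \cite{Ha} for Drinfeld modular varieties.
\item Everything has been done over $C$. For congruence subgroups of Hilbert modular groups, one expects $\overline Y$ to have a canonical model over a finite extension of $F$.
\end{enumerate}

\end{document}
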